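\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\def\dd{\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\allowdisplaybreaks

\title{\Large\bf Universal genealogy and speed for\\ branching Brownian motion killed behind its leader}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a branching Brownian motion in which particles are killed when they fall a distance of about $L$ behind the rightmost one. Within a transition zone of width $L^{o(1)}$, the killing may follow any rule that sees the positions of the particles but not their identities. We prove that, for every such rule, the genealogy on the time scale $\sqrt2L^3/\pi^2$ converges to the Bolthausen--Sznitman coalescent. If the zone has width $o(\log L)$, the speed is
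\[
\sqrt2-\frac{\pi^2}{2\sqrt2L^2}+\Big(\frac{3\pi^2}{2}+o(1)\Big)\frac{\log L}{L^3}.
\]
This establishes the universality predicted by Brunet, Derrida, Mueller and Munier throughout this class. In particular it confirms both predictions for the $L$-BBM, for which Pain [Electron. J. Probab., 2016] had obtained the first two terms of the speed.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

In a branching Brownian motion, every particle moves as a standard Brownian motion and splits at rate $1$ into two particles, which continue independently from the place of the split. When position is read as fitness, natural selection is modelled by killing the particles that fall behind. Kesten \cite{Kesten78} killed them at a barrier moving with constant speed $\theta$, and found that survival is possible exactly when $\theta<\sqrt2$. For $\theta\in(0,\sqrt2)$, a surviving population grows exponentially and takes a deterministic shape. This law of large numbers was announced in \cite{Kesten78}, proved by Louidor and Saglietti \cite{LS20}, and developed into an expansion of arbitrary order by Hou, Ren and Song \cite{HRS23}.

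A linear barrier cannot hold the population at a stable size. Much of the interest in Kesten's model comes from its role as a proxy for systems in which the population itself decides where the killing takes place. Two standard examples are the $N$-BBM, which keeps the $N$ rightmost particles, and the $L$-BBM, which kills a particle when it is at distance $L$ from the rightmost one. Brunet, Derrida, Mueller and Munier \cite{BDMM06a,BDMM06b,BDMM07} predicted that the behaviour of such systems does not depend on the details of the selection. With $N$ identified with $e^{\sqrt2L}$, the speed should be
\begin{equation}\label{speed}
\sqrt2-\frac{\pi^2}{2\sqrt2\,L^2}+\frac{3\pi^2}{2}\,\frac{\log L}{L^3}+o\Big(\frac{\log L}{L^3}\Big),
\end{equation}
and ancestral lines should merge on the time scale $L^3$ according to the coalescent of Bolthausen and Sznitman \cite{BS98}.

The first correction in \eqref{speed} was proved by B\'erard and Gou\'er\'e \cite{BG10} for branching random walks with $N$ particles, by Mueller, Mytnik and Quastel \cite{MMQ11} for the noisy FKPP equation, and by Pain \cite{Pain16} for the $L$-BBM. Berestycki, Berestycki and Schweinsberg \cite{BBS13} obtained the coalescent for Kesten's model with nearly critical $\theta$, where distinct families evolve independently. Maillard \cite{Maillard16} found the fluctuations of the $N$-BBM on the time scale $\log^3N$. He used monotone couplings, and pointed out that they distort the genealogy. For the $L$-BBM even monotonicity fails, since an additional particle may raise the barrier. To our knowledge, neither the third term of \eqref{speed} nor the genealogy has been obtained for this model.

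The aim of this paper is to prove both predictions in their universal form, for systems whose range is measured from the rightmost particle. We prescribe only the approximate distance at which selection acts, and leave the mechanism arbitrary.

Related work on selection by rank can be found in \cite{BT24,Mercer26}. Other population models with a Bolthausen--Sznitman genealogy are treated in \cite{CM17,Sch03,Sch17}.

\subsection{Main results}

Let $0\le\Delta=\Delta_L<L$. Start a branching Brownian motion, called the \emph{free process}, from $N_L\ge1$ particles at deterministic positions. A \emph{selection rule} removes particles from it, each together with all its future descendants. Let $N(t)$ be the set of remaining particles at time $t$, let $X_u(t)$ be the position of $u$, and put
\[
\nu_t:=\sum_{u\in N(t)}\delta_{X_u(t)},\qquad m_t:=\max_{u\in N(t)}X_u(t).
\]
A particle at $m_t$ is called the \emph{leader}. We make two assumptions.
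\begin{itemize}
\item[(S1)] \emph{The rule is anonymous.} Whether particles are removed at time $t$, and at which positions, is a measurable function of $(\nu_s)_{s<t}$, of the point measure of the particles present just before the removal, and of a random variable $U$ independent of the free process. Ties between particles at the same position are broken uniformly at random.
\item[(S2)] \emph{The rule has range $L$.} A particle can be removed only when it is at distance at least $L-\Delta$ from the leader. At all times, every particle of $N(t)$ is within distance $L+\Delta$ of the leader.
\end{itemize}
The $L$-BBM is the case $\Delta=0$. Between the distances $L-\Delta$ and $L+\Delta$, the rule may kill according to rank or local density, react to events at the tip, and use the whole past of $\nu$. It need not be monotone or Markovian. We take one rule and one initial configuration for each $L$, and let $L\to\infty$.

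The Bolthausen--Sznitman $n$-coalescent is the Markov chain on partitions of $\{1,\dots,n\}$ that starts from the partition into singletons and in which, when there are $k$ blocks, any given $i\ge2$ of them merge at rate $\int_0^1y^{i-2}(1-y)^{k-i}\dd y$. We denote its generator by $G$, and put $b:=\pi^2/\sqrt2$.

\begin{thrm}\label{thm1}
Assume (S1) and (S2) with $\Delta_L\le L^{o(1)}$. Fix $n\ge2$ and $T>0$, and let $t_L\ge TL^3+L^2\log N_L$. Sample $n$ particles uniformly without replacement from $N(t_L)$. For $0\le s<bT$, let $\Pi^L(s)$ be the partition in which $i$ and $j$ share a block if the $i$-th and $j$-th sampled particles have the same ancestor at time $t_L-sL^3/b$. Then, as $L\to\infty$, the finite-dimensional distributions of $(\Pi^L(s))_{0\le s<bT}$ converge to those of the Bolthausen--Sznitman $n$-coalescent.
\end{thrm}

There is no upper bound on $t_L$, so the theorem also describes the system in equilibrium. If the transition zone is narrower, the speed is universal up to the third term.

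\begin{thrm}\label{thm2}
Assume (S1) and (S2) with $\Delta_L=o(\log L)$. Then, as $L\to\infty$, both $\liminf_{t\to\infty}\E m_t/t$ and $\limsup_{t\to\infty}\E m_t/t$ have the expansion \eqref{speed}. In particular, so does the almost sure speed $v_L=\lim_{t\to\infty}m_t/t$ of the $L$-BBM.
\end{thrm}

\begin{remark}
(i) The proof shows that the population size $N=|N(t_L)|$ satisfies $\log N\sim\sqrt2L$ in probability. The time unit $L^3/b$ is therefore asymptotic to $(\log N)^3/(2\pi^2)$.

(ii) The hypothesis on $\Delta$ in Theorem \ref{thm2} is optimal: the $(L+c\log L)$-BBM satisfies (S2) with $\Delta=c\log L$, and its third term is different. In the same way, Theorem \ref{thm1} fails for $\Delta=cL$. We do not know whether it holds for all $\Delta=o(L)$.

(iii) The $N$-BBM does not satisfy (S2), and we make no claim about it.
\end{remark}

The proofs are organized as follows. We first show that, for a time of order $L^3$, the population stays in a moving strip and selection acts only in a layer of width $D=L^{o(1)}$ at its bottom (Proposition \ref{tube}). The system then lies between two processes with fixed absorbing barriers. On the time scale $L^3$ this comparison loses a factor $e^{CD}$, so it does not determine the genealogy by itself.

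The main step, Proposition \ref{mixing}, uses anonymity instead. When two particles meet, their futures can be exchanged without the rule noticing. An ancestral line is therefore almost uniformly distributed among the particles of any very small interval that it visits. For intervals of length $e^{-D^2}$, the error is small enough to absorb the factor $e^{CD}$. It follows that ancestral lines choose their families independently, with probabilities proportional to the weights of the families, whatever the rule does.

These weights are needed only over windows of length $L^{3-1/100}$, where the comparison with fixed barriers is accurate. We find their law from the survival probability in Kesten's model (Proposition \ref{families}). For the speed, we also locate the leader to within $o(\log L)$ (Proposition \ref{drift}).

The weights $Y$ and $Z$ below, and the use of an upper barrier, come from \cite{BBS13}. Travelling waves were used to describe nearly critical killed processes by Derrida and Simon \cite{DS07}. Exchanging paths at a meeting time is a classical device, see \cite{KM59}. The passage from family sizes to a coalescent follows the pattern of \cite{Sch03}.

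\section{Preliminaries}

From now on $L$ is large and $\Delta\le L^{o(1)}$. The positive constants $C,c$ may depend on parameters that have been fixed, such as $n$ and $T$. They never depend on $L$, the rule or the initial configuration. An event is \emph{negligible} if its probability is $O(L^{-k})$ for every $k$, with the same uniformity. Put
\[
\mu_\ell:=\sqrt{2-\pi^2/\ell^2},\qquad d:=\Delta+(\log L)^3,\qquad d_1:=d(\log L)^2,\qquad D:=d_1^3,\qquad \mu:=\mu_{L-4d}.
\]
Thus $D=L^{o(1)}$, $e^{-cd}$ is smaller than any power of $L$, and $\dd\mu_\ell/\dd\ell=\pi^2/(\mu_\ell\ell^3)$.

\emph{All positions are now measured in the frame moving at speed $\mu$}, so that particles have drift $-\mu$. We write $e_\mu(x):=e^{\mu x}$ and $\ip{\xi}{f}:=\int f\,\dd\xi$. The filtration $(\F_t)$ is generated by $U$, the free process and the tie-breaking choices. Given the past at a stopping time, the future is again a system satisfying (S1) and (S2).

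\subsection{Branching Brownian motion in a strip}

Let $\beta$ be a standard Brownian motion and $F\ge0$ a path functional. For the free process started from $x$, the many-to-one formula and Girsanov's theorem give
\begin{equation}\label{tilt}
\E_x\sum_ve^{\mu X_v(t)}F\big((X_v(s))_{s\le t}\big)=e^{\mu x+(1-\mu^2/2)t}\,\E F\big((x+\beta_s)_{s\le t}\big).
\end{equation}
The factor $e^{(1-\mu^2/2)t}$ is bounded for $t\le CL^2$.

Let $I=(a,a')$ have length $|I|=L+O(D)$. For a given set of initial particles, $B^I_t$ denotes the point measure of their free descendants whose lines have stayed in $I$ up to time $t$. Put
\[
\rho(x):=\mathrm{dist}(x,I^c),\qquad w_I(x):=|I|\sin\Big(\frac{\pi(x-a)}{|I|}\Big)e^{\mu x}1_I(x),\qquad \kappa_I:=\frac{\mu_{|I|}^2-\mu^2}{2}.
\]
Then $2\rho e_\mu\le w_I\le\pi\rho e_\mu\le Ce^{\mu a'}$ and $|\kappa_I|\le CD/L^3$. The mean semigroup of $B^I$ is
\begin{align}
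P^I_tf(x)&=e^{\kappa_It}\int_Ie^{\mu(x-z)}q_t(x,z)f(z)\dd z,\label{mean}\\
q_t(x,z)&:=\frac2{|I|}\sum_{k\ge1}e^{-\pi^2(k^2-1)t/(2|I|^2)}\sin\Big(\frac{k\pi(x-a)}{|I|}\Big)\sin\Big(\frac{k\pi(z-a)}{|I|}\Big).\nonumber
\end{align}
Here $e^{-\pi^2t/(2|I|^2)}q_t$ is the transition density of Brownian motion killed outside $I$. The many-to-two formula reads
\begin{equation}\label{two}
\E_x\ip{B^I_t}{f}^2=P^I_t(f^2)(x)+2\int_0^tP^I_s\big[(P^I_{t-s}f)^2\big](x)\dd s.
\end{equation}
We use the classical heat kernel estimates
\begin{align}
cL^{-3}\rho(x)\rho(z)\le q_t(x,z)&\le CL^{-3}\rho(x)\rho(z),&&t\ge L^2/2,\label{K1}\\
q_t(x,z)&\le\frac C{\sqrt t}\Big(1\wedge\frac{\rho(x)}{\sqrt t}\Big)\Big(1\wedge\frac{\rho(z)}{\sqrt t}\Big)e^{-c(x-z)^2/t},&&t\le L^2.\label{K2}
\end{align}
The reverse of \eqref{K2} holds with other constants. The Green function of the interval gives $\int_0^{L^2}q_t(x,z)\dd t\le C\rho(z)$.

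\begin{lemma}\label{strip}
We have $P^I_tw_I=e^{\kappa_It}w_I$ and $P^I_te_\mu\le Ce^{\kappa_It}e_\mu$ for all $t$. For $t\le L^3/D$, or for any $t$ if $\kappa_I=0$, the following hold.

(i) If $t\ge L^2/2$, then $P^I_te_\mu\le Cw_I/L$ and $P^I_t(w_I^2)\le Ce^{\mu a'}L^{-3}w_I$.

(ii) $\int_0^tP^I_s(w_I^2)\dd s\le Ce^{\mu a'}(e_\mu+tL^{-3}w_I)$. If $|f|\le w_I$, then $\E_x\ip{B^I_t}{f}^2\le C(1+t)e^{\mu a'}w_I(x)$. If moreover $t\ge L^2/2$, then
\[
\E_x\ip{B^I_t}{f}^2\le Ce^{\mu a'}\big(e^{\mu x}+tL^{-3}w_I(x)\big).
\]

(iii) Let $I'\subset I$ be another such interval. Then $0\le w_I-w_{I'}\le CDe_\mu$ and, for any initial configuration $\xi$,
\[
\E\big[\ip{B^I_t}{w_I}-\ip{B^{I'}_t}{w_{I'}}\big]\le C|I\setminus I'|\,tL^{-3}\ip{\xi}{w_I}+CD\ip{\xi}{e_\mu}.
\]
\end{lemma}
\textbf{Proof: } The first two assertions and (i) follow from \eqref{mean}, \eqref{K1} and \eqref{K2}. For the integral in (ii), use the Green function bound on $[0,L^2]$ and (i) afterwards. The other bounds in (ii) then follow from \eqref{two} and $w_I^2\le Ce^{\mu a'}w_I$.

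For (iii), the derivative of $\ell\sin(\pi x/\ell)$ in $\ell$ lies in $[0,\pi]$ when $0\le x\le\ell$. Moving the two ends of $I$ one at a time gives the first claim. The second follows from the eigenvalue relation and $0\le\kappa_I-\kappa_{I'}\le C|I\setminus I'|L^{-3}$.
\hfill$\Box$

\begin{lemma}\label{fill}
Let $J=[z,z+1]\subset I$ be at distance at least $1$ from the ends of $I$. For any initial configuration $\xi$,
\[
\P\big(B^I_{L^2}(J)<cL^{-3}e^{-\mu z}\ip{\xi}{w_I}\big)\le CL^8e^{\mu a'}/\ip{\xi}{w_I}.
\]
\end{lemma}
\textbf{Proof: } By \eqref{K1}, the mean is at least $2cL^{-3}e^{-\mu z}\ip{\xi}{w_I}$ for a suitable $c$. Since $1_J\le Ce^{-\mu z}w_I$, Lemma \ref{strip}(ii) bounds the variance by $CL^2e^{\mu(a'-2z)}\ip{\xi}{w_I}$. Apply Chebyshev's inequality.
\hfill$\Box$

\subsection{Some useful facts}

Let $Q_\ell(x)$ be the survival probability of branching Brownian motion with drift $-\mu_\ell$, started from $x$ and killed at $0$. Set $Q_\ell=0$ on $(-\infty,0]$. We quote two results. By \cite{HHK06}, $Q_\ell$ is continuous and solves $\frac12Q''-\mu_\ell Q'+Q-Q^2=0$ on $(0,\infty)$. By \cite[Theorem 2]{BBS11}, there is a constant $A>0$ such that
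\begin{equation}\label{BBS}
Q_\ell(\ell/2)\sim A\,\ell e^{-\mu_\ell\ell/2}\quad\mbox{as }\ell\to\infty.
\end{equation}

\begin{lemma}\label{wave}
There are numbers $\alpha_\ell\to A$ such that, for large $\ell$ and $0\le x\le\ell$,
\[
\big|Q_\ell(x)-\alpha_\ell\,\ell\sin(\pi x/\ell)e^{\mu_\ell(x-\ell)}\big|\le Ce^{\mu_\ell(x-\ell)}.
\]
\end{lemma}
\textbf{Proof: } Write $Q_\ell(x)=e^{\mu_\ell(x-\ell)}f(x)$. The process killed outside $(0,\ell-1)$ dies out, because its mean decays exponentially. So for $x\le\ell-1$, $Q_\ell(x)$ is at most the expected number of its particles that reach $\ell-1$. By optional stopping, this number is at most $e^{\mu_\ell(x-\ell+1)}\sin(\pi x/\ell)/\sin(\pi/\ell)$. Hence $f(x)\le C(1+\ell-x)$ on $[0,\ell]$.

The equation for $Q_\ell$ becomes $f''+(\pi/\ell)^2f=2e^{\mu_\ell(x-\ell)}f^2$ with $f(0)=0$. Therefore, for some $\alpha_\ell$,
\[
f(x)=\alpha_\ell\,\ell\sin\frac{\pi x}\ell+\frac{2\ell}\pi\int_0^x\sin\frac{\pi(x-y)}\ell\,e^{\mu_\ell(y-\ell)}f(y)^2\dd y.
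\]
The last term lies between $0$ and $C\int_0^\ell(1+\ell-y)^3e^{\mu_\ell(y-\ell)}\dd y\le C$. Taking $x=\ell/2$ and using \eqref{BBS} gives $\alpha_\ell\to A$.
\hfill$\Box$

\medskip
Let $\eps=\eps_L\to0$. For each $L$, let $(W_u)$ be a finite family of non-negative random variables, and put $\psi(\lambda):=\sum_u\E(1-e^{-\lambda W_u})$. We say that $(W_u)$ satisfies (N) if there are constants $c_L\to1$ with the following property:
\begin{itemize}
\item[(N)] for every $\lambda>0$ there are $\lambda_L\to\lambda$ such that $\psi(\lambda_L)=c_L\lambda_L-b\eps\lambda_L\log\lambda_L+o(\eps)$.
\end{itemize}

\begin{lemma}\label{tail}
Under (N), $\psi(\lambda)\to\lambda$ for all $\lambda>0$. Moreover, for every continuous $\varphi$ with $|\varphi(x)|\le C(x^2\wedge1)$,
\[
\eps^{-1}\sum_u\E\varphi(W_u)\longrightarrow b\int_0^\infty\varphi(x)x^{-2}\dd x.
\]
\end{lemma}
\textbf{Proof: } The functions $\phi_L(\lambda):=\eps^{-1}(\psi(\lambda)-c_L\lambda)$ are concave, so (N) implies that they converge pointwise to $-b\lambda\log\lambda$. Since $\phi_L$ is concave and $\phi_L'$ is convex, the first two derivatives converge as well. Thus $\eps^{-1}\sum_u\E(W_u^2e^{-\lambda W_u})\to b/\lambda$. Hence the measures $\eps^{-1}\sum_ux^2\P(W_u\in\dd x)$ converge vaguely on $[0,\infty)$ to $b\,\dd x$. Also
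\[
\eps^{-1}\sum_u\E\big[1-(1+\lambda W_u)e^{-\lambda W_u}\big]=\phi_L(\lambda)-\lambda\phi_L'(\lambda)\longrightarrow b\lambda.
\]
So $\limsup_L\eps^{-1}\sum_u\P(W_u>1/\lambda)\le C\lambda$, which controls the mass at infinity.
\hfill$\Box$

\medskip
For a probability vector $x=(x_u)$, let $M^x$ be the following transition matrix on partitions of $\{1,\dots,n\}$. Each block chooses an index independently with law $x$, and blocks that choose the same index merge.

\begin{lemma}\label{paintbox}
Let $W_u^-\le W_u\le W_u^+$, where the pairs $(W_u^-,W_u^+)$ are independent. Suppose that $(W_u^-)$ and $(W_u^+)$ both satisfy (N), and that $\limsup_L\sum_u\E W_u^+\le1$. Put $x_u:=W_u/\sum_vW_v$, with any convention if the sum vanishes. Then $\E M^x=\mathrm{Id}+b\eps G+o(\eps)$.
\end{lemma}
\textbf{Proof: } Fix $\eta\in(0,1/4)$. By Lemma \ref{tail}, $\sum_u\E(W_u^-\wedge\eta)\ge\eta\sum_u\E(1-e^{-W_u^-/\eta})\to1$ and $\sum_u\E(W_u^-\wedge\eta)^2\le C\eps$. For $V\ge0$ we have $\E e^{-\lambda V}\le\exp(-\lambda\E V+\lambda^2\E V^2/2)$. Consequently, outside an event of probability $e^{-c/\eps}$, we have $\sum_u(W^-_u\wedge\eta)\ge1-\eta$. In that case
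\begin{equation}\label{xup}
x_u\le\frac{W_u^+}{W_u^++1-2\eta}\quad\mbox{for all }u.
\end{equation}
Since $\eta$ is arbitrary, the assumption on the means also gives $\sum_uW_u^+\to1$ in probability.

In the other direction, $x_u\ge W_u^-/(W_u^-+\sum_{v\ne u}W_v^+)$. The last sum is independent of $W_u^-$, and is at most $1+\eta$ with probability $1-o(1)$, uniformly in $u$. For $i\ge2$ and $r>0$ we have $\int_0^\infty(x/(x+r))^ix^{-2}\dd x=1/(r(i-1))$. Applying Lemma \ref{tail} to both bounds and letting $\eta\to0$, we get
\[
\eps^{-1}\E\sum_ux_u^i\longrightarrow\frac b{i-1}=b\int_0^1y^{i-2}\dd y.
\]

By \eqref{xup} and independence, $R:=\sum_{u\ne v}x_u^2x_v^2$ has mean $O(\eps^2)$. Suppose $\pi$ has $k$ blocks. If $\pi'$ is obtained by merging $i$ of them into one, then $M^x(\pi,\pi')=\sum_ux_u^i(1-x_u)^{k-i}+O(R)$. All other off-diagonal entries are $O(R)$. Expanding $(1-x_u)^{k-i}$ finishes the proof.
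\hfill$\Box$

\section{Proofs of the main results}

\subsection{Confinement to a strip}

Define
\[
Y_t:=\ip{\nu_t}{e_\mu},\qquad y_t:=\mu^{-1}\log Y_t,\qquad g_t:=y_t-m_t\ge0.
\]
By \eqref{tilt}, $e^{-(1-\mu^2/2)t}Y_t$ is a supermartingale. The process $m$ is continuous, since the leader is never removed.

\begin{lemma}\label{retreat}
For every integer $k\ge1$, $\P(\inf_{t\le L^4}m_t\le m_0-kd)\le e^{-kd/40}$.
\end{lemma}
\textbf{Proof: } Take $m_0=0$. Let $p$ be the supremum, over rules and initial configurations, of the probability that $m$ hits $-d$ before it hits $d$ and by time $L^4$. Until $m$ leaves $(-d,d)$, nothing above $-L+2d$ is removed.

Put $s_0:=d/10$. The number of free descendants of the leader at time $s_0$ is geometric with mean $e^{s_0}$. It is therefore at least $e^{d/20}$, except with probability $e^{-d/20}$. By a first moment bound, none of these lines has gone below $-d/2$, except with probability $e^{-5s_0}$.

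For such a descendant at position $x$, let $I$ be the interval of length $L-4d$ with right end $x+1$. Then $\kappa_I=0$, and $I$ lies above $-L+3d$. For $1\le i\le L^4$, the variable $B^I_i([x-1,x])$ has mean at least $cL^{-3}$, by \eqref{K1} and the reverse of \eqref{K2}. Its second moment is at most $CL^4$, by Lemma \ref{strip}(ii). So it is positive with probability at least $cL^{-10}$, independently for different descendants.

Hence, except with probability $L^4\exp(-cL^{-10}e^{d/20})$, at each time $s_0+i$ with $0\le i\le L^4$ there is a free particle above $-d/2-1$ whose line has stayed above $-L+3d$. A given line of descent from this particle stays above $-d$ for the next unit of time, except with probability $e^{-cd^2}$. On all these events, $m$ cannot leave $(-d,d)$ through $-d$ by time $L^4$. Thus $2p\le e^{-d/40}$.

Observe $m$ at the successive times at which it has moved by $\pm d$. Along these times $e^{-m/40}$, set to $0$ after time $L^4$, is a supermartingale, since $pe^{d/40}+e^{-d/40}\le1$. The lemma follows from the maximal inequality.
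\hfill$\Box$

\begin{lemma}\label{gap}
$\E e^{g_t/d}\le C$ for all $t\ge L^2\log N_L$.
\end{lemma}
\textbf{Proof: } Put $t_0:=3L^2$ and take $m_0=0$. Lemma \ref{retreat} and the supermartingale property give
\begin{equation}\label{gtail}
\P\Big(\sup_{t\le t_0}g_t>g_0+2kd\Big)\le Ce^{-kd/40},\qquad k\ge1.
\end{equation}
We claim that
\begin{equation}\label{gstep}
\P\big(g_{t_0}>\max\{9d,\,g_0-d\}\big)\le Ce^{-d/40}.
\end{equation}
We may assume that $y_t\le y_0+d$ and $m_t>-d$ on $[0,t_0]$. If $m$ reaches $3d$ by time $t_0$, apply Lemma \ref{retreat} at that moment. It gives $m_{t_0}\ge2d$, and hence $g_{t_0}\le g_0-d$, except with probability $e^{-d/40}$.

Until $m$ reaches $3d$, removals occur only below $-L+4d$. Let $Y^\circ_i$ be the part of $Y_i$ carried by particles above $-L+10d$. Suppose that $Y^\circ_i>e^{6\mu d}$ at some integer time $i\le L^2$ before $m$ has reached $3d$. At the first such time, apply Lemma \ref{fill} with $I=(-L+7d+2,3d+2)$ and $J=[3d,3d+1]$. It shows that $m$ reaches $3d$ by time $2L^2$, except with probability $CL^8e^{-3\mu d}$.

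There remains the case where $m<3d$ on $[0,t_0]$ and $Y_i^\circ\le e^{6\mu d}$ for all $i\le L^2$. We split $Y_{t_0}$ into two parts and bound their means on this event by \eqref{tilt}. Particles with an ancestor counted in some $Y_i^\circ$ contribute at most $CL^2e^{6\mu d}$. The ancestors of the other particles were in $[-L-2d,-L+10d]$ at all integer times up to $L^2$. They contribute at most $CY_0e^{-cL^2/d^2}$. By Markov's inequality, $y_{t_0}\le\max\{8d,y_0-2d\}$ except with probability $Ce^{-d}$. This proves \eqref{gstep}.

From \eqref{gtail} and \eqref{gstep} we get $\E e^{g_{t_0}/d}\le e^9+\frac12e^{g_0/d}$. Since $e^{g_0/d}\le N_L^{1/d}$, iteration gives $\E e^{g_{kt_0}/d}\le2e^9+2^{-k}N_L^{1/d}$. This is bounded for $k\ge\frac13\log N_L-1$. Intermediate times are covered by \eqref{gtail}.
\hfill$\Box$

\begin{prop}\label{tube}
Fix $T>0$ and let $s\ge L^2\log N_L$. Outside a negligible event,
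\[
m_s-d\le m_t\le y_t\le m_s+D/2\quad\mbox{for all }t\in[s,s+TL^3].
\]
\end{prop}
\textbf{Proof: } The lower bound is Lemma \ref{retreat}. For the upper bound, cut the time interval into $\lceil Td_1\rceil$ pieces of length at most $L^3/d_1$. By Lemma \ref{gap}, outside a negligible event $g\le d_1$ at the start of every piece.

Consider one piece, translate so that it starts with $m=0$, and put $I:=(-L-3d,3d_1)$. Then $e^{\kappa_It}$ is bounded during the piece. Until $m\le-d$ or $y\ge2d_1$, all particles are at distance at least $1$ from the ends of $I$, so that $Y_t\le\ip{B_t^I}{w_I}$. The martingale $e^{-\kappa_It}\ip{B^I_t}{w_I}$ starts from at most $CLe^{\mu d_1}$. Hence $y$ reaches $2d_1$ during the piece with probability at most $CLe^{-\mu d_1}+e^{-d/40}$. Finally, $2d_1\lceil Td_1\rceil\le D/2$.
\hfill$\Box$

\subsection{The population at regular times}

We now work on a time interval as in Proposition \ref{tube}. Shift time so that the interval is $[0,TL^3]$, and shift space so that $m_0=L+2D$. Put
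\[
\ell:=L+4D,\qquad\zeta:=\inf\{t\ge0:\ m_t<\ell-3D\mbox{ or }y_t>\ell-D\}.
\]
The event $\{\zeta\le TL^3\}$ is negligible. By (S2),
\begin{equation}\label{geometry}
\mbox{before $\zeta$, all particles lie in $[D/2,\ell-D]$ and all removals occur below $4D$.}
\end{equation}
The symbols $w,\kappa,P_t,B_t,q_t$ without an interval now refer to $(0,\ell)$. Define
\[
Z_t:=\ip{\nu_t}{w},\qquad\Lambda_t:=\mu^{-1}\log Z_t.
\]
Before $\zeta$ we have $Y_t\le Z_t\le\ell Y_t$ and $\ell-3D\le\Lambda_t\le\ell-D/2$. We call a time $t$ \emph{regular} if $t<\zeta$ and $Y_t\le L^{-9/10}Z_t$. The \emph{weight} of a set of particles is the sum of $w$ over their positions.

\begin{lemma}\label{LLN}
Let $s$ be a stopping time. Let $t\in[L^2/2,D^3L^2]$ and $S\subset N(s)$ be $\F_s$-measurable, and let $\nu^S$ be the point measure of the remaining descendants of $S$. If $|f|\le w$, then on the event that $s$ is regular,
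\[
\E\Big[\big|\ip{\nu^S_{s+t}}{f}-\ip{\nu^S_s}{P_tf}\big|\,;\ \zeta>s+t\ \Big|\ \F_s\Big]\le L^{-2/5}Z_s.
\]
\end{lemma}
\textbf{Proof: } Condition on $\F_s$. Let $I':=(4D,\Lambda_s)$, and start $B$ and $B':=B^{I'}$ from $S$. By \eqref{geometry}, $B'_t\le\nu^S_{s+t}\le B_t$ on $\{\zeta>s+t\}$. Put $f':=fw_{I'}/w$. Any measure $\xi$ with $B'_t\le\xi\le B_t$ satisfies
\[
|\ip{\xi}{f}-\ip{B'_t}{f'}|\le\ip{B_t}{w}-\ip{B'_t}{w_{I'}}.
\]
By Lemma \ref{strip}(iii), the right side has mean at most $CDL^{-9/10}Z_s$. We use this for $\xi=\nu^S_{s+t}$ and for $\xi=B_t$, noting that $\E\ip{B_t}{f}=\ip{\nu^S_s}{P_tf}$. It remains to bound the variance of $\ip{B'_t}{f'}$. By Lemma \ref{strip}(ii), it is at most $Ce^{\mu\Lambda_s}(Y_s+tL^{-3}Z_s)\le CL^{-9/10}Z_s^2$.
\hfill$\Box$

\begin{lemma}\label{regular}
A deterministic time $t\in[3D^2L^2,TL^3]$ is regular with probability at least $1-CL^{-1/10}$. If $t\ge4D^2L^2$, then also $\P(|N(t)|<e^{\mu(\ell-8D)})\le CL^{-1/10}$.
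\end{lemma}
\textbf{Proof: } Put $k_0:=\lfloor D^2\rfloor$ and $t_i:=t-(2k_0-i)L^2$ for $0\le i\le k_0$. If $t_i<\zeta$ is not regular, Lemma \ref{strip}(i) gives
\[
\E[Y_{t_{i+1}};\zeta>t_{i+1}\mid\F_{t_i}]\le CZ_{t_i}/L\le CL^{-1/10}Y_{t_i}.
\]
Before $\zeta$, $Y$ varies by a factor of at most $e^{2\mu D}$. So the probability that $\zeta>t$ and no $t_i$ is regular is at most $e^{2\mu D}(CL^{-1/10})^{k_0}$, which is negligible.

Let $s$ be the first regular $t_i$. By Lemma \ref{strip}(i), $Y_t\le\frac12L^{-9/10}Z_s$ except with probability $CL^{-1/10}$. By Lemma \ref{LLN} with $f=w$, $Z_t\ge\frac12Z_s$ except with probability $CL^{-2/5}$. This proves the first claim.

For the second, we may assume that $s:=t-L^2$ is regular. Take $I=(4D,\ell-5D)$ and $J=[4D+1,4D+2]$. Then $\ip{\nu_s}{w_I}\ge Z_s-CDY_s\ge\frac12e^{\mu(\ell-3D)}$. Apply Lemma \ref{fill} and \eqref{geometry}.
\hfill$\Box$

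\medskip
We need the following scales:
\[
h:=L/D^3,\qquad\vartheta:=L^2/D^5,\qquad r:=L^2/D^9,\qquad k_0:=\lfloor D^2\rfloor.
\]
The interval $[h,\ell-h)$ is called the \emph{band}. We divide it into half-open \emph{cells} of a common length $\delta\in[\frac12e^{-D^2},e^{-D^2}]$. For a time $s$, put
\[
\T_s:=\{s+DL^2+i\vartheta:\ 1\le i\le k_0\},\qquad s^+:=\max\T_s.
\]

\begin{lemma}\label{short}
Let $h'\ge h$ and $t\le10h'^2/D^3$, and let $J\subset[z,\ell-h']$ with $z\ge0$. If $\xi$ is a configuration in $(0,\ell)$ with $\ip{\xi}{e_\mu}\le e^{\mu\ell}$, then
\[
\int\E_x\big[B_t(J)^2\big]\,\xi(\dd x)\le e^{2\mu(\ell-z)-cD^3}.
\]
\end{lemma}
\textbf{Proof: } By \eqref{tilt}, $P_u1_J(x)\le Ce^{\mu(x-z)}\P(x+\beta_u\in J)$ for $u\le t$. If $x\le\ell-h'/2$, then $e^{\mu x}\le e^{\mu\ell-D^3}$. Otherwise $\P(x+\beta_u\in J)\le e^{-cD^3}$. In both cases
\[
(P_u1_J)^2(x)\le Ce^{\mu(\ell-2z)-cD^3}e^{\mu x}.
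\]
Insert this in \eqref{two}. The first term of \eqref{two} contributes at most $Ce^{\mu(\ell-z)}\le Ce^{2\mu(\ell-z)-\mu h'}$.
\hfill$\Box$

\medskip
A \emph{colouring at time $s$} is a map $\chi:N(s)\to\{1,\dots,n\}$ determined by $\F_s$ and by an auxiliary variable independent of the system. Descendants inherit colours. Let $\nu^a_t$ be the point measure of the particles of colour $a$, and put $p_a:=\ip{\nu_s^a}{w}/Z_s$.

\begin{lemma}\label{cells}
Let $s\ge3D^2L^2$ be deterministic with $s^+\le TL^3$, and take a colouring at time $s$. Outside an event of probability $CL^{-1/10}$, for all $t\in\T_s$, all cells $J$ and all colours $a$,
\begin{equation}\label{goodcells}
\nu_t(J)\ge e^{\sqrt L},\qquad\Big|\frac{\nu^a_t(J)}{\nu_t(J)}-p_a\Big|\le L^{-1/10}.
\end{equation}
\end{lemma}
\textbf{Proof: } By Lemma \ref{regular}, we may assume that $s$ is regular and $\zeta>s^+$. Fix $t\in\T_s$ and a colour $a$.

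{\bf Step 1:} We find the conditional mean given the configuration at time $t-r$. Put $w_k(x):=\ell\sin(k\pi x/\ell)e^{\mu x}$. Then $|w_k|\le kw$ and $P_uw_k=e^{\kappa u-\pi^2(k^2-1)u/(2\ell^2)}w_k$. As $t-r-s\ge DL^2$, Lemma \ref{LLN} shows that
\[
E_k:=\big|\ip{\nu^a_{t-r}}{w_k}-1_{\{k=1\}}p_aZ_s\big|/Z_s
\]
has mean at most $2kL^{-2/5}$ on the event considered. Define
\[
V(x):=\int e^{\mu y}q_r(y,x)\,\nu^a_{t-r}(\dd y)=\frac2{\ell^2}\sum_{k\ge1}e^{-\pi^2(k^2-1)r/(2\ell^2)}\sin\Big(\frac{k\pi x}\ell\Big)\ip{\nu^a_{t-r}}{w_k}.
\]
Then
\[
\sup_{0<x<\ell}\Big|\frac{\ell^2V(x)}{2Z_s\sin(\pi x/\ell)}-p_a\Big|\le\sum_{k\ge1}ke^{-\pi^2(k^2-1)r/(2\ell^2)}E_k.
\]
The right side has mean at most $L^{-2/5+o(1)}$. So it is at most $L^{-1/5}$, for all $t\in\T_s$ and all $a$ at once, except with probability $L^{-1/5+o(1)}$.

Start $B$ from $\nu^a_{t-r}$. By \eqref{mean}, for every cell $J$ the conditional mean of $B_r(J)$ is then $n_J(p_a+O(L^{-1/5}))$, where
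\[
n_J:=\frac{2Z_se^{\kappa r}}{\ell^2}\int_Je^{-\mu x}\sin\frac{\pi x}\ell\,\dd x\ \ge\ e^{\mu(\ell-z)-2D^2},\qquad z:=\inf J.
\]

{\bf Step 2:} We show concentration. By Lemma \ref{short} with $h'=h$, the conditional variance of $B_r(J)$ is at most $e^{-cD^3}n_J^2$. By \eqref{geometry}, $B_r(J)-\nu^a_t(J)$ is non-negative, and counts only particles whose lines went below $4D$ during $[t-r,t]$. By \eqref{tilt}, the mean number of such particles in $J$ is at most $Ce^{\mu(\ell-z)}e^{-ch^2/r}\le e^{-cD^3}n_J$.

There are at most $2\ell e^{D^2}$ cells. A union bound gives $\nu^a_t(J)=n_J(p_a+O(L^{-1/5}))$ for all $t,J,a$, outside a further negligible event. Summing over $a$ and using $\ell-z\ge h$, we obtain \eqref{goodcells}.
\hfill$\Box$

\subsection{Ancestral lines}

Fix a deterministic time $t_f\in[4D^2L^2,TL^3]$, and sample $n$ particles from $N(t_f)$. For $t\le t_f$, let $\Pi_t$ be the partition of the sample according to ancestors at time $t$. Blocks are ordered by their least elements. Put
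\[
\cO:=\{\zeta>t_f,\ |N(t_f)|\ge e^{\mu(\ell-8D)}\}.
\]
This event depends only on the path of $\nu$, and $\P(\cO^c)\le CL^{-1/10}$ by Lemma \ref{regular}.

\begin{prop}\label{mixing}
Let $s\ge3D^2L^2$ be deterministic, with $s^+\le t_f-1$.

(i) If $s^+=t_f-1$, then $\Pi_s$ is the partition into singletons, except with probability $CL^{-1/10}$.

(ii) Let $N(s)$ be divided into families in an $\F_s$-measurable way, and let $x$ be the vector of the fractions of $Z_s$ that they carry. Let $\Pi'$ be the partition of the sample according to the family of the ancestor at time $s$. Then, for every event $H$ determined by $(\Pi_t)_{s^+\le t\le t_f}$ and all partitions $\pi,\pi'$,
\[
\E\Big|\P(H,\Pi_s=\pi,\Pi'=\pi'\mid\F_s)-\P(H,\Pi_s=\pi\mid\F_s)M^x(\pi,\pi')\Big|\le CL^{-1/10}.
\]
\end{prop}
Here and below, fractions of $Z_s$ are replaced by an arbitrary probability vector when $\zeta\le s$.

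\medskip\noindent
\textbf{Proof: } {\bf Step 1:} We show that the sampled lines visit the band at a common time. For $t\le TL^3$ we have $P_t1\le P_te_\mu\le e^{CD}e_\mu$. Hence, for every $\F_t$-measurable $S\subset N(t)$ and every $j$,
\begin{equation}\label{crude}
\P(\cO,\mbox{ the $j$-th sampled particle descends from }S\mid\F_t)\le e^{CD}\sum_{u\in S}e^{\mu(X_u(t)-\ell)}.
\end{equation}
After time $\vartheta$, a Brownian motion started anywhere lies in $(0,h)\cup[\ell-h,\ell)$ with probability at most $2h/\sqrt{2\pi\vartheta}\le D^{-1/2}$. Use \eqref{crude} at time $s^+$, and \eqref{tilt} from time $s+DL^2$. The probability that $\cO$ occurs and the $j$-th line is outside the band at $k_0/n$ or more times of $\T_s$ is then at most
\[
e^{CD}\,2^{k_0}D^{-k_0/(2n)},
\]
which is negligible. So on $\cO$, outside a negligible event, there is a time of $\T_s$ at which all $n$ lines are in the band. Let $\sigma$ be the \emph{last} such time. Events that mention $\sigma$ are understood to include its existence.

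{\bf Step 2:} We show that the ancestors at time $\sigma$ are almost uniform in their cells. Fix $t\in\T_s$ and a partition $\pi$ with $k$ blocks. Condition on $\F_t$, and assume that $t<\zeta$ and that every cell contains at least $e^{\sqrt L}$ particles. For $\mathbf u=(u_1,\dots,u_k)\in N(t)^k$, let $\Xi(\mathbf u)$ be the event that $\cO$ and $H$ occur, $\sigma=t$, $\Pi_t=\pi$, and the $i$-th block has ancestor $u_i$ at time $t$ for each $i$. Put
\[
f(\mathbf u):=\P(\Xi(\mathbf u)\mid\F_t).
\]
Then $\sum_{\mathbf u}f(\mathbf u)\le1$, and $f$ is supported on tuples of distinct particles in the band.

For distinct $u,v$ in the same cell, let $\mathcal M(u,v)$ be the event that they meet before time $t+\delta$, and that neither has branched or been removed up to their first meeting. On this event, exchange the free subtrees of $u$ and $v$ from the meeting time onwards, and carry the sample along. By the strong Markov property, the exchange preserves the law of the free process. By (S1), it leaves the path of $\nu$ unchanged and maps remaining particles to remaining particles. It is therefore a measure-preserving involution of the system together with its sample.

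Let $\mathbf u$ have distinct entries, let $v$ be a particle in the cell of $u_i$ that is not an entry, and let $\mathbf u'$ be $\mathbf u$ with $u_i$ replaced by $v$. On $\Xi(\mathbf u)\cap\mathcal M(u_i,v)$, the exchange moves the ancestor of block $i$ from $u_i$ to $v$. It does not change $\cO$, the partitions from time $t$ on, the cells of the lines at time $t$, or their positions at later times of $\T_s$. In particular it preserves $\{\sigma=t\}$. Hence
\begin{equation}\label{swap}
\P(\Xi(\mathbf u)\cap\mathcal M(u_i,v)\mid\F_t)=\P(\Xi(\mathbf u')\cap\mathcal M(u_i,v)\mid\F_t).
\end{equation}

On $\cO$, the event $\mathcal M(u,v)$ can fail only if, within time $\delta$, the two Brownian motions do not meet, or one of them branches or moves by more than $1$. This has probability at most $C\sqrt\delta$. The sum of $e_\mu$ over the free descendants of $u$ at time $t+\delta$ has second moment at most $Ce^{2\mu X_u(t)}$. By \eqref{crude} at time $t+\delta$ and the Cauchy--Schwarz inequality,
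\begin{equation}\label{nomeet}
\P\big(\cO,\ \mathcal M(u,v)^c,\mbox{ the $j$-th sampled particle descends from }u\mid\F_t\big)\le e^{CD}\delta^{1/4}e^{\mu(X_u(t)-\ell)}.
\end{equation}

Let $\mathcal A_if$ be the average of $f$ as $u_i$ runs over the particles of its cell. We sum $|f(\mathbf u)-f(\mathbf u')|$ over $\mathbf u$ and average over $v$. By \eqref{swap}, \eqref{nomeet} and $Y_t\le e^{\mu\ell}$,
\[
\|f-\mathcal A_if\|_1\le2e^{CD}\delta^{1/4}+2ke^{-\sqrt L},
\]
where the second term accounts for tuples with repeated entries. The operators $\mathcal A_i$ are contractions of $\ell^1$, and $\delta\le e^{-D^2}$. Therefore
\begin{equation}\label{flat}
\|f-\mathcal A_1\cdots\mathcal A_kf\|_1\le e^{-d}.
\end{equation}

{\bf Step 3:} We show that the ancestors have almost independent colours. Take a colouring $\chi$ at time $s$ and colours $\mathbf a=(a_1,\dots,a_k)$. Suppose that \eqref{goodcells} holds at time $t$. The function $\mathcal A_1\cdots\mathcal A_kf$ is constant on products of cells, so \eqref{flat} gives
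\[
\sum_{\mathbf u\mbox{ \scriptsize with colours }\mathbf a}f(\mathbf u)=\Big(\prod_{i=1}^kp_{a_i}+O(L^{-1/10})\Big)\sum_{\mathbf u}f(\mathbf u)+O(e^{-d}).
\]
Sum over $t\in\T_s$. The events $\{\sigma=t\}$ are disjoint, so the exceptional event of Lemma \ref{cells} is counted only once. We obtain
\begin{equation}\label{colours}
\E\Big|\P(H,\Pi_\sigma=\pi,\mbox{ the blocks have colours }\mathbf a\mid\F_s,\chi)-\P(H,\Pi_\sigma=\pi\mid\F_s)\prod_ip_{a_i}\Big|\le CL^{-1/10}.
\end{equation}

Apply this first to the colouring that gives independent uniform colours to the particles of $N(s)$. At a regular time, a single particle has weight at most $CDL^{-9/10}Z_s$. Indeed, above $\ell-4D$ we have $w\le CDe_\mu$, and below this level $w\le CDe^{\mu(\ell-4D)}$. Hence $\E|p_a-1/n|\le CL^{-1/10}$.

Fix $i\ne j$, and let $\Gamma$ be the event that they are in different blocks of $\Pi_\sigma$. By \eqref{colours}, the probability that $\Gamma$ occurs and $i,j$ have the same colour is $\P(\Gamma)/n+O(L^{-1/10})$. Since the colours are independent of the genealogy, the same probability equals
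\[
\P(\Gamma)/n+(1-1/n)\,\P(\Gamma,\mbox{ $i$ and $j$ are in the same block of }\Pi_s).
\]
Consequently,
\begin{equation}\label{nomerge}
\P(\sigma\mbox{ exists and }\Pi_s=\Pi_\sigma)\ge1-CL^{-1/10}.
\end{equation}
In particular, \eqref{colours} remains true with $\Pi_s$ in place of $\Pi_\sigma$.

{\bf Step 4:} We prove (ii). Give the families independent uniform colours, and let $\Pi''$ be the partition of the sample by colour. Given the system and the sample, $\Pi''$ has law $R(\Pi',\cdot)$, where $R:=M^{(1/n,\dots,1/n)}$. Now average \eqref{colours} over the colouring. For each $\pi''$, the $L^1$ distance between
\[
\sum_{\pi'}\P(H,\Pi_s=\pi,\Pi'=\pi'\mid\F_s)R(\pi',\pi'')\quad\mbox{and}\quad\P(H,\Pi_s=\pi\mid\F_s)\,(M^xR)(\pi,\pi'')
\]
is at most $CL^{-1/10}$. The matrix $R$ is triangular for the refinement order, has positive diagonal, and does not depend on $L$. Multiplying by $R^{-1}$ gives (ii).

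{\bf Step 5:} We prove (i). Put $t':=t_f-1-k_0\vartheta$, so that $t'\le\sigma$ and $t_f-t'\le2L^2/D^3$. By \eqref{nomerge}, it suffices to show that on $\cO$ the ancestors at time $t'$ are distinct, outside a negligible event.

On $\cO$, at most $e^{\mu\ell/2}$ particles are above $\ell/2$ at time $t_f$. So we may assume that the sample lies in $(0,\ell/2]$. By Lemma \ref{short} with $h'=\ell/2$ and $z=0$, the expected number of pairs in $(0,\ell/2]$ with a common ancestor at time $t'$ is at most $e^{2\mu\ell-cD^3}$. On $\cO$, the total number of pairs is at least $e^{2\mu\ell-CD}$. This proves (i).
\hfill$\Box$

\subsection{Evolution over one window}

In this subsection $\eps\in[L^{-1/100},2L^{-1/100}]$ and $\tau:=\eps L^3$. The time $s$ is deterministic, with $3D^2L^2\le s\le TL^3-\tau$.

\begin{prop}\label{families}
For $u\in N(s)$, let $x_u$ be the fraction of $Z_{s+\tau}$ carried by the descendants of $u$. Then, uniformly in $s$ and $\eps$,
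\[
\E\big|\E[M^x\mid\F_s]-\mathrm{Id}-b\eps G\big|=o(\eps).
\]
\end{prop}
\textbf{Proof: } By Lemma \ref{regular}, we may assume that $s$ is regular. Condition on $\F_s$, count time from $s$, and write $Y,Z,\Lambda$ for the values at time $s$. For $a\in\{D/4,5D\}$, put
\[
W^a_u:=Z^{-1}\ip{B^{(a,\ell)}_\tau}{w},\quad\mbox{the process being started from $u$ alone.}
\]
By \eqref{geometry}, unless $\zeta$ occurs during the window, the weight of the descendants of $u$ lies between $ZW_u^{5D}$ and $ZW_u^{D/4}$. Also $\sum_u\E W_u^{D/4}\le e^{\kappa\tau}\to1$. By Lemma \ref{paintbox}, it suffices to verify (N) for $(W_u^a)$, for each of the two values of $a$, along an arbitrary sequence of regular configurations.

{\bf Step 1:} We write down an exact identity. Fix $z\in\mathbb R$ and put
\[
\ell':=\Lambda-a+z,\qquad\mu':=\mu_{\ell'},\qquad\iota:=(\mu'-\mu)\tau,\qquad Q(x):=Q_{\ell'}(x-a).
\]
Note that $|\iota|\le CD\eps\to0$. Let $B'$ be the free process killed on the line $t\mapsto a+(\mu'-\mu)t$. Relative to this line, particles have drift $-\mu'$. By the branching property,
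\begin{equation}\label{exact}
Q(x)=1-\E_x\prod_{v\in B'_\tau}\big(1-Q(X_v(\tau)-\iota)\big).
\end{equation}

Put $\lambda_L:=\alpha_{\ell'}e^{-\mu'z-\mu\iota}$, so that $\lambda_L\to Ae^{-\sqrt2z}$. We use Lemma \ref{wave}, Lemma \ref{strip}(iii) and $|\mu'-\mu|\le CD/L^3$. They show that, for $x\in(0,\ell)$,
\begin{equation}\label{Qapprox}
Q(x)=\lambda_Le^{\mu\iota}\frac{w(x)}Z+O(D)e^{\mu(x-\Lambda)},\qquad Q(x-\iota)=\lambda_L\frac{w(x)}Z+O(D)e^{\mu(x-\Lambda)}.
\end{equation}
Outside $(a,\Lambda+z)$, both sides of each relation are of the order of the error term. Moreover $\min\{w/Z,(w/Z)^2\}\le CD^2e^{\mu(x-\Lambda)}$. Hence
\begin{equation}\label{factor}
\big|1-Q(x-\iota)-e^{-\lambda_Lw(x)/Z}\big|\le CD^2e^{\mu(x-\Lambda)}.
\end{equation}

{\bf Step 2:} We compare \eqref{exact} with $\psi(\lambda_L)$. Let $B^\pm$ be the processes in the intervals $(a\pm|\iota|,\ell)$. Apply optional stopping to the martingale of the interval $(0,\ell+1)$. It shows that the expected number of families in which a line reaches $\ell$ before $0$ and by time $\tau$ is at most $CZe^{-\mu\ell}\le Ce^{-\mu D/2}$.

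In every other family, both $B'_\tau$ and $B^{(a,\ell)}_\tau$ lie between $B^+_\tau$ and $B^-_\tau$. Summing \eqref{exact} over the initial particles and using \eqref{factor}, we get
\[
\Big|\psi(\lambda_L)-\sum_uQ(X_u(0))\Big|\le Ce^{-\mu D/2}+\frac{CD^2}Z\,\E\ip{B^-_\tau}{e_\mu}+\frac CZ\,\E\ip{B^-_\tau-B^+_\tau}{w}.
\]
By Lemma \ref{strip}(i) and (iii), the right side is at most $C(D^2/L+|\iota|\eps+DL^{-9/10})=o(\eps)$. By \eqref{Qapprox} and regularity, $\sum_uQ(X_u(0))=\lambda_Le^{\mu\iota}+O(DL^{-9/10})$. Thus
\[
\psi(\lambda_L)=\lambda_Le^{\mu\iota}+o(\eps).
\]

{\bf Step 3:} We identify the dependence on $\lambda_L$. The formula for $\dd\mu_\ell/\dd\ell$ gives
\[
\mu\iota=c'_L+\pi^2z\eps+o(\eps),\qquad c_L':=\mu(\mu_{\Lambda-a}-\mu)\tau\to0,
\]
and $c'_L$ does not depend on $z$. Since $\pi^2z=b\log A-b\log\lambda_L+o(1)$, we conclude that
\[
\psi(\lambda_L)=e^{c'_L}(1+b\eps\log A)\lambda_L-b\eps\lambda_L\log\lambda_L+o(\eps).
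\]
As $z$ runs over $\mathbb R$, the limit of $\lambda_L$ runs over $(0,\infty)$. This is (N).
\hfill$\Box$

\medskip
The next proposition is needed only for the speed. Put $L_*:=L+\frac3{\sqrt2}\log L$.

\begin{prop}\label{drift}
Assume that $\Delta=o(\log L)$ and that $\tau$ is an integer. Fix $\eta\in(0,1)$. For large $L$, on the event that $s$ is regular,
\[
\Big|\E\Big[\log\frac{Z_{s+\tau}}{Z_s};\,\zeta>s+\tau\,\Big|\,\F_s\Big]-\mu\tau(\mu_{L_*}-\mu)\Big|\le C\eta\,\eps\log L+CD\,\P(\zeta\le s+\tau\mid\F_s),
\]
where $C$ does not depend on $\eta$.
\end{prop}
\textbf{Proof: } Condition on $\F_s$, count time from $s$, and write $Y,Z,\Lambda$ for the initial values. Put
\[
\gamma:=\eta\log L,\qquad m_*:=\Lambda-\tfrac3{\sqrt2}\log L,\qquad a_*:=m_*-L.
\]
Then $e^{\mu(\Lambda-m_*)}\sim L^3$. An interval $I$ of length $L_*+O(\gamma)$ has
\begin{equation}\label{kappa}
\kappa_I\tau=\mu\tau(\mu_{L_*}-\mu)+O(\eta\,\eps\log L).
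\end{equation}
On $\{\zeta>\tau\}$ we have $|\log(Z_\tau/Z)|\le CD$.

{\bf Step 1:} The leader is rarely far above $m_*$. A free particle at $z$ has a descendant above $x$ within unit time with probability at most $C\min\{1,e^{2\mu(z-x)}\}$. Integrating this against \eqref{mean} and using \eqref{K1}, we get, for $i\ge L^2$ and $x\in[\ell-4D,\ell]$,
\begin{equation}\label{high}
\P\big(m_t\ge x\mbox{ for some }t\in[i,i+1],\ t<\zeta\big)\le CDL^{-3}e^{\mu(\Lambda-x)}.
\end{equation}

{\bf Step 2:} The leader is never far below $m_*$. Let $I:=(4D,a')$ with $a':=m_*-\gamma/2+2$, and let $J:=[a'-2,a'-1]$. By \eqref{K1} and \eqref{K2},
\[
P^I_u1_J\le Ce^{-\mu a'}\big((1+u)^{-3/2}+L^{-3}\big)w_I\quad\mbox{for }u\le\tau.
\]
Insert this in \eqref{two}. Bound $P^I_v(w_I^2)$ by $Ce^{\mu a'}w_I$ for $v\le L^2$, and by Lemma \ref{strip}(i) for $v\ge L^2$. For $2L^2\le t\le\tau$, this gives
\[
\E_x\big[B^I_t(J)^2\big]\le CL^{-3}e^{-\mu a'}w_I(x),\qquad\mbox{while}\qquad\E_xB^I_t(J)\ge cL^{-3}e^{-\mu a'}w_I(x).
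\]
So $\P_x(B^I_t(J)>0)\ge cL^{-3}e^{-\mu a'}w_I(x)$. Since $\ip{\nu_0}{w_I}\ge Z/2$, independence of the families yields $\P(B^I_t(J)=0)\le\exp(-cL^{\mu\eta/2})$.

Use this at all integer times. Within a unit of time, a given line falls by $\gamma/2$ with probability at most $e^{-c\gamma^2}$. Put $t_1:=\lceil2L^2\rceil$. Outside a negligible event, we get $m_t\ge m_*-\gamma$ for all $t\in[t_1,\tau]$ with $t<\zeta$. By (S2), all particles are then above $a_*-2\gamma$.

{\bf Step 3:} We prove the upper bound. Use the supermartingale property of $Y$ up to time $t_1$ and \eqref{high} afterwards. The probability that $m$ reaches $\Lambda+\gamma$ before $\tau\wedge\zeta$ is at most
\[
C(L^{-9/10}+D\eps)e^{-\mu\gamma}\le\eps L^{-\eta}.
\]
Let $I^+:=(a_*-2\gamma,\Lambda+\gamma)$. Let $\widehat B$ be the free process killed outside $(0,\ell)$ until time $t_1$, and outside $I^+$ afterwards. On $\{\zeta>\tau\}$, and outside the two exceptional events just described, $Z_\tau\le\ip{\widehat B_\tau}{w}$. By Lemma \ref{strip},
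\[
\E\ip{\widehat B_\tau}{w}\le\big(e^{\kappa t_1+\kappa_{I^+}(\tau-t_1)}+CD/L\big)Z=\big(1+\kappa_{I^+}\tau+o(\eps)\big)Z.
\]
Use $\log x\le x-1$ on the good event and the bound $CD$ on the exceptional ones. The expectation in the proposition is then at most $\kappa_{I^+}\tau+o(\eps)+\P(\zeta\le\tau)$.

{\bf Step 4:} We prove the lower bound. Let $I^-:=(a_*+\gamma,\Lambda-\gamma)$, $w':=w_{I^-}$, $B':=B^{I^-}$ and $V:=\ip{B'_\tau}{w'}/Z$. By Lemma \ref{strip},
\begin{equation}\label{V}
\E V=1+\kappa_{I^-}\tau+O(D^2\eps^2),\qquad\mathrm{Var}(V)\le C\eps L^{-\eta}.
\end{equation}

Let $\Gamma_i$ be the event in \eqref{high} with $x=m_*+\gamma/2$. By (S2) and \eqref{geometry}, a line of $B'$ can be removed during $[i,i+1]$, before $\zeta$, only if $\Gamma_i$ occurs and the line goes below $4D$ in that period. Let $K_i$ be the contribution to $V$ of the lines that go below $4D$ during $[i,i+1]$, and put $K:=\sum_{i<\tau}1_{\Gamma_i}K_i$. Then $Z_\tau/Z\ge V-K$ on $\{\zeta>\tau\}$.

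By \eqref{tilt}, lines that go below $4D$ during $[i,i+1]$ and are above $5D$ at time $i+1$ contribute at most $e^{-cD^2}$ to $\E K$ in total. Put $f:=w'1_{(0,5D]}$. Conditioning at time $i+1$ gives
\[
\E K\le\frac2Z\sum_{i<\tau}\E\big[1_{\Gamma_i}\ip{B'_{i+1}}{f}\big]+e^{-cD^2}.
\]
For $i<L^2$, \eqref{K1} and \eqref{K2} give $\E\ip{B'_{i+1}}{f}\le CD^3Y/(i+1)$.

For $i\ge L^2$, \eqref{high} gives $\P(\Gamma_i)\le CDL^{-\mu\eta/2}$, and we claim that
\begin{equation}\label{bottom}
\E\ip{B'_{i+1}}{f}^2\le CD^6L^{-6}Z^2.
\end{equation}
The mean is at most $CD^3L^{-3}Z$ by \eqref{K1}. For $u\le\tau$, \eqref{K1} and \eqref{K2} give $P^{I^-}_uf\le CD^3L^{-3}w'$ on $[\ell/2,\ell)$. On $(0,\ell/2]$ we have $P^{I^-}_uf\le CDe_\mu$. Hence
\[
(P^{I^-}_uf)^2\le CD^6L^{-6}w'^2+CD^2e^{\mu\ell/2}e_\mu.
\]
Now \eqref{two} and Lemma \ref{strip}(ii) bound the variance by $CD^6L^{-6}Z^2+e^{\mu\ell/2+CD}Z$. Since $Z\ge e^{\mu(\ell-3D)}$, \eqref{bottom} follows. By the Cauchy--Schwarz inequality,
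\begin{equation}\label{K}
\E K\le L^{-9/10+o(1)}+\eps L^{-\mu\eta/4+o(1)}\le\eps L^{-\eta/4}.
\end{equation}

For a large enough constant $C'$, on $\{\zeta>\tau\}$,
\[
\log(Z_\tau/Z)\ge(V-1)-C'D(V-1)^2-C'DK.
\]
Indeed, if $V\ge3/4$ and $K\le1/4$, this follows from $Z_\tau/Z\ge V-K$. Otherwise the right side is below the a priori bound $-CD$. The right side never exceeds $1$. By \eqref{V} and \eqref{K}, the expectation in the proposition is therefore at least $\kappa_{I^-}\tau-o(\eps)-\P(\zeta\le\tau)$. Together with Step 3 and \eqref{kappa}, this completes the proof.
\hfill$\Box$

\bigskip\noindent
\textbf{Proof of Theorem \ref{thm1}:} Apply the preceding subsections to the time interval $[t_L-TL^3,t_L]$, so that $t_f=TL^3$. Fix finitely many times in $(0,bT)$ and a partition for each of them. Let $\mathcal C$ be the event that $\Pi^L$ takes these values.

Choose times $3D^2L^2\le s_0<s_1<\dots<s_J$ with the following properties: they include the ancestral times occurring in $\mathcal C$, $s_J^+=t_f-1$, and $s_j-s_{j-1}=\eps_jL^3$ with $\eps_j\in[L^{-1/100},2L^{-1/100}]$. Then $J\le TL^{1/100}$. Let $M_j$ be the matrix of Proposition \ref{families} for the window $[s_{j-1},s_j]$. Let $E_j$ be the diagonal projection onto the partition prescribed at time $s_j$, or the identity if none is prescribed. Let $H_j$ be the event that the prescriptions at all times $s_i$ with $i>j$ are met. Define the row vectors
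\[
\mathbf h_j(\pi):=\P(H_j,\Pi_{s_j}=\pi\mid\F_{s_j}).
\]

Define column vectors by $\mathbf v_0:=E_0\mathbf 1$ and $\mathbf v_j:=E_jM_j\mathbf v_{j-1}$. The vector $\mathbf v_j$ is $\F_{s_j}$-measurable, with entries in $[0,1]$. Apply Proposition \ref{mixing}(ii) at time $s_j$, with families given by the ancestors at time $s_{j-1}$. It yields
\[
\E[\mathbf h_{j-1}\mathbf v_{j-1}]=\E[\mathbf h_j\mathbf v_j]+O(L^{-1/10}).
\]
We have $\P(\mathcal C)=\E[\mathbf h_0\mathbf v_0]$ and $JL^{-1/10}\to0$. Let $\mathbf e$ be the unit row vector of the partition into singletons. By Proposition \ref{mixing}(i),
\[
\P(\mathcal C)=\E\big[\mathbf e\,E_JM_J\cdots E_1M_1E_0\mathbf 1\big]+o(1).
\]

Now condition successively on $\F_{s_{J-1}},\dots,\F_{s_0}$. By Proposition \ref{families}, each $M_j$ may be replaced by the stochastic matrix $e^{b\eps_jG}$ at a cost $o(\eps_j)$, uniformly in $j$. Since $\sum_j\eps_j\le T$ and $t_f-s_J=o(L^3)$, $\P(\mathcal C)$ converges to the corresponding probability for the Markov chain with generator $G$.
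\hfill$\Box$

\bigskip\noindent
\textbf{Proof of Theorem \ref{thm2}:} Fix $T\ge1$ and $\eta\in(0,1)$. Put $\tau:=\lceil L^{3-1/100}\rceil$ and $J:=\lceil TL^3/\tau\rceil$. Let $s\ge L^3+L^2\log N_L$, and apply the preceding subsections to the interval $[s-L^3,s+(T+1)L^3]$.

Before $\zeta$ we have $0\le\log Z_t-\mu y_t\le\log\ell$. Sum Proposition \ref{drift} over the $J$ windows that make up $[s,s+J\tau]$. By Lemma \ref{regular}, windows that start at a time which is not regular contribute at most $CJDL^{-1/10}=o(1)$ in total. Lemmas \ref{retreat} and \ref{gap} and the supermartingale property of $Y$ give $\E(y_{s+J\tau}-y_s)^2\le CL^6$. So the negligible event that $\zeta$ occurs in the interval also contributes $o(1)$. Hence, uniformly in $s$,
\[
\big|\E(y_{s+J\tau}-y_s)-J\tau(\mu_{L_*}-\mu)\big|\le(C_T\,\eta+2)\log L,
\]
where $C_T$ does not depend on $\eta$.

Sum this over consecutive intervals, use $\E g_t\le Cd$ from Lemma \ref{gap}, and return to the original frame. Every limit point of $\E m_t/t$ is then within
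\[
\frac{C_T\,\eta+2}{T}\,\frac{\log L}{L^3}
\]
of $\mu_{L_*}$, for all large $L$. Let $\eta\to0$ and then $T\to\infty$. Since $\mu_{L_*}$ has the expansion \eqref{speed}, the first assertion follows.

For the $L$-BBM, $m_t/t$ converges almost surely to a constant $v_L$ by \cite{Pain16}. The variable $m_t$ lies between the minimum and the maximum of the free process, so $(m_t/t)_{t\ge1}$ is bounded in $L^2(\P)$. Therefore $\E m_t/t\to v_L$.
\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BG10} J. B\'erard and J.-B. Gou\'er\'e. Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} {\bf 298} (2010), 323--342.

\bibitem{BBS11} J. Berestycki, N. Berestycki and J. Schweinsberg. Survival of near-critical branching Brownian motion. \emph{J. Stat. Phys.} {\bf 143} (2011), 833--854.

\bibitem{BBS13} J. Berestycki, N. Berestycki and J. Schweinsberg. The genealogy of branching Brownian motion with absorption. \emph{Ann. Probab.} {\bf 41} (2013), 527--618.

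\bibitem{BT24} J. Berestycki and O. Tough. Selection principle for the $N$-BBM. Preprint, 2024.

\bibitem{BS98} E. Bolthausen and A.-S. Sznitman. On Ruelle's probability cascades and an abstract cavity method. \emph{Comm. Math. Phys.} {\bf 197} (1998), 247--276.

\bibitem{BDMM06a} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier. Phenomenological theory giving the full statistics of the position of fluctuating pulled fronts. \emph{Phys. Rev. E} {\bf 73} (2006), 056126.

\bibitem{BDMM06b} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier. Noisy traveling waves: effect of selection on genealogies. \emph{Europhys. Lett.} {\bf 76} (2006), 1--7.

\bibitem{BDMM07} \'E. Brunet, B. Derrida, A. H. Mueller and S. Munier. Effect of selection on ancestry: an exactly soluble case and its phenomenological generalization. \emph{Phys. Rev. E} {\bf 76} (2007), 041104.

\bibitem{CM17} A. Cortines and B. Mallein. A $N$-branching random walk with random selection. \emph{ALEA Lat. Am. J. Probab. Math. Stat.} {\bf 14} (2017), 117--137.

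\bibitem{DS07} B. Derrida and D. Simon. The survival probability of a branching random walk in presence of an absorbing wall. \emph{Europhys. Lett.} {\bf 78} (2007), 60006.

\bibitem{HHK06} J. W. Harris, S. C. Harris and A. E. Kyprianou. Further probabilistic analysis of the Fisher--Kolmogorov--Petrovskii--Piscounov equation: one sided travelling-waves. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 42} (2006), 125--145.

\bibitem{HRS23} H. Hou, Y.-X. Ren and R. Song. Asymptotic expansion for branching killed Brownian motion with drift. arXiv preprint, 2023.

\bibitem{KM59} S. Karlin and J. McGregor. Coincidence probabilities. \emph{Pacific J. Math.} {\bf 9} (1959), 1141--1164.

\bibitem{Kesten78} H. Kesten. Branching Brownian motion with absorption. \emph{Stochastic Process. Appl.} {\bf 7} (1978), 9--47.

\bibitem{LS20} O. Louidor and S. Saglietti. A strong law of large numbers for super-critical branching Brownian motion with absorption. \emph{J. Stat. Phys.} {\bf 181} (2020), 1112--1137.

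\bibitem{Maillard16} P. Maillard. Speed and fluctuations of $N$-particle branching Brownian motion with spatial selection. \emph{Probab. Theory Related Fields} {\bf 166} (2016), 1061--1173.

\bibitem{Mercer26} J. Mercer. Branching Brownian motion with rank-based selection and reaction-diffusion equations. arXiv:2605.04860.

\bibitem{MMQ11} C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. \emph{Invent. Math.} {\bf 184} (2011), 405--453.

\bibitem{Pain16} M. Pain. Velocity of the $L$-branching Brownian motion. \emph{Electron. J. Probab.} {\bf 21} (2016), no. 28.

\bibitem{Sch03} J. Schweinsberg. Coalescent processes obtained from supercritical Galton--Watson processes. \emph{Stochastic Process. Appl.} {\bf 106} (2003), 107--139.

\bibitem{Sch17} J. Schweinsberg. Rigorous results for a population model with selection II: genealogy of the population. \emph{Electron. J. Probab.} {\bf 22} (2017), no. 38.

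\end{thebibliography}

\end{document}
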